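\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{parskip}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conv}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gen}{\operatorname{Gen}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\CF}{\widehat{\mathit{CF}}}

\title{A $\tau$-Invariant for Each Morava $K$-Theory}
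\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Manolescu-Sarkar refined grid homology to a stable homotopy type, and Tao gave an algorithm for its second Steenrod square. We show that a refinement of this kind carries new four-dimensional information. To each field spectrum $E$ we attach a concordance homomorphism $\tau_E$, which bounds the slice genus and is the Ozsv\'ath-Szab\'o invariant when $E$ is mod $2$ homology. We then realize every map from a finite spectrum to the sphere, $2$-locally, in the extremal Alexander grading of a knot. It follows that the invariants given by the Morava $K$-theories at the prime $2$ are linearly independent, even on topologically slice knots. At every positive finite height, they determine the slice genus of knots for which the bound $\nu^+$ from the knot Floer complex is off by an arbitrarily large amount.
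\end{abstract}

\maketitle

\section{Introduction}

Knot Floer homology, due to \cite{OSknot} and \cite{Ras}, is one of the main tools for studying the smooth concordance group $\mathcal{C}$ and the slice genus $g_4$. It yields the homomorphism $\tau \colon \mathcal{C} \to \Z$ of \cite{OStau}. The full knot Floer complex yields the bound $\max(\nu^+(K), \nu^+(-K)) \leq g_4(K)$ of \cite{HW}, which is at least as strong as those from $\tau$, $\nu$ and $\Upsilon$. (Here $-K$ is the reversed mirror of $K$.) A homomorphism on $\mathcal{C}$ which bounds $g_4$ from below, with equality on positive torus knots, is called a \textit{slice-torus invariant} (see \cite{Liv}, \cite{Lew}). Besides $\tau$, examples come from Khovanov-Rozansky homology and from gauge theory; see \cite{ISST} for a recent list.

Grid diagrams give a combinatorial definition of knot Floer homology (\cite{MOS}, \cite{OSS}) and of $\tau$ (\cite{SarTau}). Following the program of Cohen-Jones-Segal (\cite{CJS}), Manolescu-Sarkar (\cite{MS}) lifted the complex of a grid diagram to a filtered spectrum, and conjectured that it is a knot invariant. Tao (\cite{Tao}) made its second Steenrod square computable, and showed that this square vanishes for knots with at most $14$ crossings.

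The point of such a refinement is to see more than homology does. In Khovanov homology this has been achieved: Lipshitz-Sarkar (\cite{LS}) used Steenrod squares to improve Rasmussen's slice genus bound. To our knowledge, the literature contains no topological application of knot Floer homotopy. In this paper we give one.

A \textit{field spectrum} is an associative ring spectrum whose homotopy ring is a graded field. Our main examples are the Morava $K$-theories $K(n)$ at the prime $2$, where $K(0) = H\mathbb{Q}$ and $K(\infty) = H\F$. We associate to a grid diagram a filtration of the sphere spectrum $\Sph$, and let $\tau_E$ be the first level that surjects onto $E_*\Sph$.

\begin{theorem}\label{thmA}
For every field spectrum $E$, the integer $\tau_E(K)$ defines a homomorphism $\tau_E \colon \mathcal{C} \to \Z$ with $|\tau_E(K)| \leq g_4(K)$ and $\tau_E(T_{p,q}) = (p-1)(q-1)/2$ for coprime $p, q > 0$. For $E = H\F$ it is the Ozsv\'ath-Szab\'o invariant $\tau$.
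\end{theorem}

Our main task is to show that these invariants are new. We do so by proving that the equality of $\tau_E$ with the Seifert genus $g$ can encode any map of finite spectra to $\Sph$.

\begin{theorem}\label{thmB}
Let $\varphi \colon Y \to \Sph$ be a map, where $Y$ is a finite spectrum with $H_*(Y; \F) \neq 0$. There is a knot $K \subset S^3$ such that, for every $2$-local field spectrum $E$, we have $\tau_E(K) = g(K)$ if and only if $E_*\varphi \neq 0$.
\end{theorem}

The periodicity theorem of Hopkins-Smith (\cite{HS}) now has consequences for knot concordance.

\begin{theorem}\label{thmC}
The homomorphisms $\tau_{K(n)}$, $0 \leq n \leq \infty$, are linearly independent on the subgroup of topologically slice knots.
\end{theorem}

\begin{theorem}\label{thmD}
For all integers $n, N \geq 1$ there is a topologically slice knot $K$ with $\tau_{K(n)}(K) = g_4(K) = g(K)$, such that $\nu^+(K)$, $\nu^+(-K)$ and all $|\tau_{K(m)}(K)|$ with $m \neq n$ are at most $g_4(K) - N$.
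\end{theorem}

\begin{remark}
As in \cite{MS}, our spectra come from obstruction theory for a complex of positive domains. We use posets, in the spirit of \cite{SarShell}, in place of flow categories, and we do not prove that the two constructions agree. We also do not decide whether some $\tau_E$ is nonzero on a knot whose knot Floer complex is locally trivial. The restriction to the prime $2$ comes from the use of $\F$ coefficients in Section \ref{secforced}.
\end{remark}

\textbf{Organization of the paper.} Section \ref{secposet} defines the grid posets and computes their obstruction groups. \\
Section \ref{secreal} turns these posets into spectra. \\
Section \ref{secfilt} introduces the Alexander filtration, and Section \ref{secmoves} studies it under grid moves and saddles. \\
Section \ref{secconc} proves Theorem \ref{thmA}. \\
Section \ref{secforced} explains how to read the lowest filtration level from a Heegaard diagram. \\
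Section \ref{secind} builds Heegaard diagrams from graphs and proves Theorem \ref{thmB}. \\
Section \ref{secmorava} proves Theorems \ref{thmC} and \ref{thmD}.

\section{Grid Posets}\label{secposet}

We use the following notation and facts, for which see \cite{OSS} and \cite[Section 2]{MS}.

\begin{itemize}
\item The $n \times n$ grid is the torus $\R^2/n\Z^2$. For $0 \leq i, j < n$, the square $(i,j)$ is $[i,i+1] \times [j,j+1]$. It lies in the column $V_i$ and the row $H_j$.

\item A generator is a permutation $x$ of $\{1, \dots, n\}$, drawn as the points $(k, x(k))$. We put $R_x(i,j) = \#\{k \leq i : x(k) \leq j\}$.

\item A domain from $x$ to $y$ is an integer function $D$ on the squares such that, at each lattice point, $D(\mathrm{NE}) + D(\mathrm{SW}) - D(\mathrm{NW}) - D(\mathrm{SE})$ is the coefficient of that point in $x - y$. The domains vanishing on the square $(0,0)$ are
\[D = R_x - R_y + \sum_{i \geq 1} a_i V_i + \sum_{j \geq 1} b_j H_j, \quad \text{of Maslov index } \mu(D) = \inv(y) - \inv(x) + 2\sum a_i + 2\sum b_j,\]
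where $\inv$ counts inversions.

\item A positive domain ($D \geq 0$) of index $k$ is a composite of $k$ empty rectangles \cite[Lemma 2.1]{MS}. For $k = 2$ there are exactly two such decompositions, unless $D$ is a row or a column, when there is one.
\end{itemize}

The lone decomposition of an annulus causes the bubbling in \cite{MS} and \cite{Tao}. We supply a second decomposition by letting an annulus be crossed in two half steps. This is the familiar device of cancelling curvature with a Koszul matrix factorization.

\begin{definition}
Let $\PP_n$ be the set of triples $z = (x, \xi, \eta)$, with $x$ a generator and $\xi, \eta \in \Z^{n-1}$. Put $\xi_0 = \eta_0 = 0$. The heights of $z$ in the square $(i,j)$ are the four integers
\[h_z(i,j;\epsilon,\epsilon') = R_x(i,j) + \left\lfloor \frac{\xi_i + \epsilon}{2} \right\rfloor + \left\lfloor \frac{\eta_j + \epsilon'}{2} \right\rfloor, \qquad \epsilon, \epsilon' \in \{0,1\}.\]
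We declare $z \geq z'$ if $h_z \geq h_{z'}$. The degree of $z$ is $|z| = -\inv(x) + \sum \xi_i + \sum \eta_j$. A box is a subset of the form $\{|\xi_i|, |\eta_j| \leq N \text{ for all } i, j\}$.
\end{definition}

Equivalently, $(x,\xi,\eta) \geq (x',\xi',\eta')$ if and only if the domain
\begin{equation}\label{eqorder}
D = R_x - R_{x'} + \sum \left\lfloor \frac{\xi_i - \xi_i'}{2} \right\rfloor V_i + \sum \left\lfloor \frac{\eta_j - \eta_j'}{2} \right\rfloor H_j
\end{equation}
is positive. The difference in degree is $\mu(D)$ plus the number of odd entries of $(\xi - \xi', \eta - \eta')$. So a covering relation lowers the degree by one, and is either a rectangle or a \textit{half step}, which lowers one entry of $\xi$ or $\eta$ by one. Every interval of length two is a \textit{diamond}, that is, it has four elements. We call a graded poset with this property \textit{thin}. The functions $\xi_i, \eta_j$ are order-preserving, so boxes are convex.

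A \textit{sign assignment} on a finite thin poset $P$ attaches $\pm 1$ to each covering relation so that the resulting map $\partial$ on $C(P) = \Z\langle P \rangle$ has $\partial^2 = 0$. Let $\End(P)$ be the complex of endomorphisms of $C(P)$ that preserve the span of every lower set. It has one generator $(z \geq z')$, of degree $|z'| - |z|$, for each comparable pair. Over $\F$ it is defined without signs.

\begin{definition}
A finite thin poset $P$ is rigid if it has a sign assignment for which the homology of $\End(P)$ is $\Z$, in degree $0$.
\end{definition}

Products and opposites of rigid posets are rigid. The next proof uses the filtration of \cite[Section 3]{MS}.

\begin{prop}\label{rigid}
Every box in $\PP_n$ is rigid.
\end{prop}

\begin{proof}
Fix a generator $y$ and integers $a_i, b_j \geq 0$ with $a_0 = a_n = b_0 = b_n = 0$. Put $f(i,j) = R_y(i,j) + a_i + b_j$ for $0 \leq i,j \leq n$. We first show that $S = \{x : R_x \leq f\}$ has a largest element. Let
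\[\bar f(i,j) = \min_{i',j'} \big( f(i',j') + \max(i - i', 0) + \max(j - j', 0) \big).\]
Each $R_x$ is nondecreasing and $1$-Lipschitz in each variable, so $R_x \leq f$ if and only if $R_x \leq \bar f$. In particular $\bar f \geq R_y$. Taking $(i',j') = (0,n)$ or $(n,0)$ shows that $\bar f = R_y$ on the boundary of $[0,n]^2$. The expression being minimized is submodular in $(i,-j,i',-j')$, and partial minimization preserves submodularity. Hence the mixed second differences of $\bar f$ are nonnegative integers. They sum to $1$ along each row and column, so $\bar f = R_{y'}$ for a generator $y'$.

Suppose $y'(i) < y'(i+1)$ for some $i$. Every generator $x$ with $x(i) < x(i+1)$ satisfies $R_x(i,j) = \min(R_x(i-1,j) + 1, R_x(i+1,j))$. It follows that $S$ is closed under exchanging $x(i)$ and $x(i+1)$. This matches its elements by rectangles in the column $V_i$, so the complex spanned by $S$ is acyclic. Otherwise $y'$ is the decreasing permutation $w_0$, and $S = \{w_0\}$. The generators just above $w_0$ are obtained by raising one value $R_{w_0}(i,n-i) = 0$ to $1$. So this case occurs exactly when every $f(i,n-i)$ vanishes, that is, when $y = w_0$ and all $a_i, b_j$ are zero.

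Now consider $\End$ of a box, over $\F$ or over $\Z$ with any sign assignment. Call a pair $(z \geq z')$ \textit{small} if both permutations are $w_0$ and all entries of $(\xi - \xi', \eta - \eta')$ are $0$ or $1$. The other pairs span a subcomplex. Filter it by $z$ and $(\xi', \eta')$. By (\ref{eqorder}), each graded piece is spanned by a set $S \neq \{w_0\}$ as above, so the subcomplex is acyclic. The small pairs correspond to the cells of the cubical complex $[-N,N]^{2n-2}$, with incidence numbers $\pm 1$. Collapsing this cube to a vertex cancels all generators but one, of degree $0$.

It remains to find a sign assignment. The sum of all pairs of degree $-2$ is a cycle over $\F$, because an interval of length three in a thin poset has as many atoms as coatoms. So it is the boundary of a chain of degree $-1$. Give the covering relations in that chain the sign $-1$.
\end{proof}

\section{Realizing Posets by Spectra}\label{secreal}

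We work in the $\infty$-category of spectra. For a finite poset $P$, a \textit{$P$-spectrum} is a functor $\X$ from lower sets of $P$ to spectra which sends $\emptyset$ to $0$ and unions to pushouts over intersections. It amounts to an arbitrary functor on $P$, given by the values on principal lower sets. A convex set $Q$ is a difference $L \setminus L'$ of lower sets, and we put $\X(Q) = \X(L)/\X(L')$. In this way $\X$ restricts to a $Q$-spectrum.

\begin{definition}
A realization of a finite thin poset $P$ is a $P$-spectrum with $\X(\{z\}) \simeq \Sph^{|z|}$ for all $z$, in which the attaching map of each covering relation has degree $\pm 1$. A $2$-local realization is defined likewise, with $2$-local spheres and units of $\Z_{(2)}$.
\end{definition}

\begin{lemma}\label{lift}
A rigid poset has a realization. Any two are related by an equivalence, which is unique up to homotopy and sign. Any two $2$-local realizations are also equivalent.
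\end{lemma}

\begin{proof}
Regard $C = C(P)$ as a functor from $P$ to $H\Z$-modules, and lift it along the Postnikov tower of $\Sph$. The $k$-th stage is a square-zero extension of the previous one by $\Sigma^k H\pi_k\Sph$ \cite[Section 7.4.1]{HA}. So the obstruction to lifting a bounded below diagram of modules is a map $C \to \Sigma^{k+2} C \otimes \pi_k\Sph$ \cite[Section 16.2]{SAG}. It lies in $H_{-k-2}(\End(P) \otimes \pi_k\Sph) = 0$. The limit of the lifts is a bounded below $P$-spectrum $\X$ with $\X \wedge H\Z \simeq C$ \cite[Section 19.2]{SAG}, which is a realization.

The cellular chain complex of any realization is given by a system of units on the covering relations with $\partial^2 = 0$. The ratio of two such systems is a cycle of degree $-1$ in $\End(P)$ with coefficients in the group of units. It is therefore a boundary, and the two complexes agree after rescaling the generators. The mapping spectrum between two realizations is then a finite spectrum with chain complex $\End(P)$. By the Hurewicz theorem its $\pi_0$ is $\Z$, and the two generators are equivalences. The $2$-local case is the same, with $\Z_{(2)}$ in place of $\Z$.
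\end{proof}

By a realization of $\PP_n$ we mean realizations of all the boxes, with an equivalence from each to the restriction of the next. By Proposition \ref{rigid} and Lemma \ref{lift}, one exists, and it is unique up to equivalence. We denote it by $\X$.

\begin{conv}
A convex set $Q \subset \PP_n$ is admissible if its degrees are bounded and each of its elements lies above only finitely many others. We then let $\X(Q)$ be the colimit over the finite lower sets of $Q$. We call $Q$ acyclic if its chain complex is, and in that case $\X(Q) \simeq 0$. We say that an inclusion of lower sets is an equivalence if it induces one on $\X$.
\end{conv}

Uniqueness has three consequences, each up to an overall suspension. First, $\X$ is preserved by translations of $(\xi, \eta)$. Second, its Spanier-Whitehead dual is the realization of $\PP_n^{\mathrm{op}}$. Third, its restriction to a convex copy of $\PP_{n_1} \times \PP_{n_2}$ is the smash product of the realizations of the factors.

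\begin{lemma}\label{push}
Let $Q$ be admissible, $\Lambda$ a poset with finite principal lower sets, $\pi \colon Q \to \Lambda$ order-preserving, and $P \subset \Lambda$ finite. Suppose that $\X(\pi^{-1}(\lambda)) \simeq 0$ for $\lambda \notin P$. Then there is a $P$-spectrum whose value on $\Lambda' \cap P$ is $\X(\pi^{-1}\Lambda')$ for every convex $\Lambda' \subset \Lambda$. The same holds $2$-locally.
\end{lemma}

\begin{proof}
Send a lower set of $P$ to $\X(\pi^{-1}\Lambda')$, where $\Lambda'$ is the lower set of $\Lambda$ that it generates. An inclusion of lower sets of $\Lambda$ having the same intersection with $P$ induces an equivalence. This gives both the pushout property and the stated values.
\end{proof}

\section{The Filtered Grid Spectrum}\label{secfilt}

A \textit{diagram} $\G$ is a grid with one $O$ and one $X$ in each row and column, such that the square $(0,0)$ contains an $O$, called $O_0$. A square may contain both an $O$ and an $X$. These markings are then called \textit{free}, and they represent a split unknot.

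Let $x^+$ be the generator formed by the northeast corners of the $O$'s, and let $z^+ = (x^+, 0, 0)$. Define $\T = \T(\G) \subset \PP_n$ to be the convex set of $z$ having the same heights as $z^+$ in every square with an $O$. On $\T$ the entries of $\xi$ and $\eta$ are even, so each square has a single height. We subtract $h_{z^+}$, so that $h_z$ is a domain from $x$ to $x^+$ which avoids the $O$'s.

Thus $\T$ covers the set of generators, and its covering relations are the rectangles avoiding the $O$'s. As a poset it does not depend on which marking is $O_0$. The deck transformations add domains $\sum_O k_O (H_O - V_O)$, where $H_O$ and $V_O$ are the row and column of $O$. Such a domain has coefficient
\begin{equation}\label{eqdeck}
k_O - k_{O'} \quad \text{in the square } H_O \cap V_{O'}.
\end{equation}
It has index $0$, and only finitely many such domains satisfy a given upper bound. Hence $\T$ is admissible. We suspend $\X$ so that the cell $z^+$ has dimension $0$.

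Recall from \cite[Section 4.3]{OSS} the Maslov functions $M_O(x) = \mathcal{J}(x - \mathbb{O}, x - \mathbb{O}) + 1$ and $M_X$. Here $\mathcal{J}$ is the symmetrized bilinear count of pairs of points with one northeast of the other, computed in $[0,n)^2$. These functions are unchanged by translations of the torus, and $M_O(x^+) = 1 - n$. Define the \textit{level}
\[a(z) = \tfrac12 \big( M_O(x) - M_X(x) + n - 1 \big) = a(z^+) + \sum_X h_z(X).\]
For a knot this is the Alexander grading plus $n - 1$. The sets $\T_k = \{a \leq k\}$ are lower sets of $\T$.

A \textit{block} $B$ is the intersection of a cyclic interval of at least two columns with one of at least two rows. Its \textit{interior} consists of its squares outside its first and last rows and columns. Let $N_B(z)$ be the number of points of $x$ that lie between the four corner squares of $B$.

\begin{lemma}\label{acyclic}
A convex set $\Omega \subset \T$ is acyclic in each of the following cases.
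\begin{enumerate}
\item[(a)] For some $O$, membership in $\Omega$ does not depend on the heights in $H_O$, and some linear combination of heights which is negative on $H_O - V_O$ is bounded below on $\Omega$. The same holds with rows and columns exchanged.
\item[(b)] Some block $B$ has an $O$ in a corner and none in its interior, membership in $\Omega$ does not depend on the heights in the interior of $B$, and $N_B \geq 2$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the row $H_O$ in (a), and the interior of $B$ in (b). Filter $\Omega$ by the heights outside $S$. We claim that only finitely many elements of $\Omega$ satisfy a given upper bound on these heights. In (a), formula (\ref{eqdeck}) bounds all differences $k_{O'} - k_{O''}$ with $O', O'' \neq O$, and bounds $k_O - k_{O'}$ from below. The given linear combination bounds $k_O - k_{O'}$ from above. In (b), the row and column of the corner $O$ miss $S$, so all $k_O - k_{O'}$ are bounded.

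It therefore suffices to show that the graded pieces are acyclic. In (a), a piece has two elements, joined by a rectangle in $H_O$ that avoids $O$. In (b), a piece consists of all $N_B!$ arrangements of the points inside $B$ on fixed sets of lines. Exchanging the two leftmost points matches these in pairs, by rectangles lying between two fixed vertical lines. Filtering by the heights outside that strip leaves only these rectangles.
\end{proof}

\begin{lemma}\label{delete}
Let $\G'$ be obtained from $\G$ by deleting the row and column of some $O \neq O_0$. (The $X$'s play no role here.) A lower set $\Lambda$ of integer functions on the squares of $\G'$ defines lower sets $L \subset \T(\G)$ and $L' \subset \T(\G')$, by the condition that the heights in these squares lie in $\Lambda$. There are equivalences $\X(L) \simeq \X(L')$, compatible with enlarging $\Lambda$.
\end{lemma}

\begin{proof}
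Let $O$ lie in the square $(i,j)$. Let $\PP \subset \PP_n$ be the convex set on which the four heights in this square equal those of $z^+$. Let $\pi(z)$ record the heights of $z \in \PP$ outside $V_i \cup H_j$, lowered by $1$ in the squares $(k,l)$ with $k > i$ and $l > j$. In terms of points, $\pi$ merges the two lines bounding $V_i$, merges the two lines bounding $H_j$, and removes one point from the merged crossing. So $\pi(z) \in \PP_{n-1}$ exactly when $x$ contains a corner of $O$.

The covering relations within a fiber of $\pi$ are the rectangles in $H_j$ or $V_i$ that avoid $O$. Each element is an end of exactly one rectangle of each kind. If $x$ contains no corner of $O$, these two rectangles commute. The fiber is then a disjoint union of diamonds, and is acyclic.

Otherwise, both rectangles end at $z$ if $x$ contains the southwest or northeast corner, and both start at $z$ if not. Following rectangles of the two kinds alternately, we visit all the generators in the fiber (there are four or two), and return to $x$ having added $\pm(H_j - V_i)$. So the fiber is one infinite zigzag. Its spectrum is a sphere, generated by any minimal element. A point at the southwest corner of $O$ takes part in $i + j - 2R_x(i,j)$ inversions, and $2R_x(i,j) + \xi_i + \eta_j$ is constant on $\PP$. So this sphere has dimension $|\pi(z)|$ plus a constant.

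By Lemma \ref{push} we obtain compatible spectra on the boxes of $\PP_{n-1}$, with the correct cells. We check that all attaching degrees are $\pm 1$. A half step matches two fibers element by element, so it has degree $\pm 1$. Next, $\partial^2 = 0$ on each diamond. The diamond of an annulus then shows that all rectangles contained in a single $V_k$ or $H_k$ with $k \neq 0$ have degree $\pm 1$.

Any other rectangle $r$ misses $V_0$ or $H_0$, say $V_0$. Follow $r$ by the rectangle of width one that starts in its leftmost column. The composite is an L-shaped hexagon. Its other decomposition consists of a rectangle of width one and a rectangle narrower than $r$. By induction on the width, $r$ has degree $\pm 1$.

We have thus produced a realization of $\PP_{n-1}$, and it is equivalent to $\X$. Since $\pi(z^+) = z^+$, the lemma follows by taking colimits.
\end{proof}

The element $z^+$ is minimal in $\T$. Deleting the $O$'s one at a time shows that its inclusion is an equivalence
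\[\Sph \simeq \X(\T).\]
Fix a field spectrum $E$. Call a lower set $L \subset \T$ \textit{onto} if $E_*\X(L) \to E_*\Sph$ is surjective, or equivalently nonzero.

\begin{definition}
$t(\G) = \min \{k : \T_k \text{ is onto}\}$.
\end{definition}

The minimum exists because $a$ takes finitely many values. Suppose that the marking $O$ in Lemma \ref{delete} is free. Adding it to $\G'$, along with a point at its southwest corner, lowers both $M_O$ and $M_X$ by $1$ and raises $n$ by $1$. Therefore
\begin{equation}\label{eqfree}
t(\G) = t(\G') + \tfrac12.
\end{equation}

\begin{lemma}\label{sum}
Let $\G_1, \G_2$ have sizes $n_1, n_2$. Let $\G$ have size $n = n_1 + n_2$, and let its $O$'s be those of $\G_1$ together with those of $\G_2$ translated by $(n_1,n_1)$. Block sum of permutations identifies $\T(\G_1) \times \T(\G_2)$ with a lower set of $\T(\G)$, on which $\X$ is the smash product. It sends $(z^+, z^+)$ to $z^+$. The heights in the squares with indices in $[0,n_1]^2$ are those of the first factor, and the heights in the squares with indices in $[n_1,n]^2$ are those of the second, with indices read cyclically.
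\end{lemma}

\begin{proof}
Map $\PP_{n_1} \times \PP_{n_2}$ to $\PP_n$ by taking the block sum and concatenating $\xi$ and $\eta$, with $\xi_{n_1} = \eta_{n_1} = 0$. The image is obtained by fixing the heights in the squares $(n_1,0)$, $(0,n_1)$ and $(n_1,n_1)$, so it is convex. Differences of heights on the image are sums of those of the two factors. The first factor contributes zero on $[n_1,n]^2$, and the second contributes zero on $[0,n_1]^2$. So the order is the product order, and $\X$ restricts to the smash product.

On $\T(\G)$, the heights in $(n_1,0)$ and $(0,n_1)$ have sum $n_1 - R_x(n_1,n_1) \geq 0$. The set on which both vanish is therefore a lower set, and it is $\T(\G_1) \times \T(\G_2)$.
\end{proof}

\section{Grid Moves}\label{secmoves}

Suppose that two opposite corners of a block $B$ contain $X$'s. The \textit{swap} along $B$ moves them to the other two corners. It does not change $\T$ or $\X$.

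\begin{lemma}\label{swap}
Let $\G'$ be obtained from $\G$ by a swap along a block $B$ with no markings in its interior.
\begin{enumerate}
\item[(a)] If $B$ has no interior squares, or has an $O$ in a corner, then $|t(\G') - t(\G)| \leq \frac12$.
\item[(b)] If one of the two swapped $X$'s is free in $\G$, then $t(\G') = t(\G) - \frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $M_X$ gives $a' = a \pm (N_B - \frac12)$, with the plus sign when the $X$'s move to the northeast and southwest corners. Hence $a' - a > \frac12$ implies $N_B \geq 2$, which is impossible if $B$ has no interior squares. By Lemma \ref{acyclic}(b), the inclusion $\T_k \cap \T'_{k+1/2} \subset \T_k$ is an equivalence. So $t(\G') \leq t(\G) + \frac12$, and (a) follows by symmetry.

For (b), let $O$ be the free marking and let $k = t(\G)$. Let $v$ be the height at the new $X$ in $V_O$, and put $u = a' - v$. The lower set
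\[L = \T_k \cap \{u \leq k - \tfrac12\} \cap \{v \leq 0\}\]
lies in $\T'_{k-1/2}$. Its complement in $\T_k$ is the union of the upper sets $\Omega_1 = \T_k \cap \{u \geq k + \frac12\}$ and $\Omega_2 = \T_k \cap \{v \geq 1\}$.

The function $a$ does not depend on the heights in $H_O \cup V_O$. The function $u$ does not depend on those in $V_O$, and drops by one when $V_O - H_O$ is added. So $\Omega_1$ is acyclic by Lemma \ref{acyclic}(a). Likewise $\Omega_2$ is acyclic, using $v$ and the row $H_O$. On $\Omega_1 \cap \Omega_2$ we have $a' - a \geq \frac32$, so this set is acyclic by Lemma \ref{acyclic}(b). Thus $L \subset \T_k$ is an equivalence, and $t(\G') \leq k - \frac12$. Part (a) gives equality.
\end{proof}

\begin{prop}\label{invariance}
For diagrams without free markings, $t(\G)$ depends only on the oriented link $L$ represented by $\G$. If $U$ is a split unknot, then $t(L \sqcup U) = t(L) + \frac12$. An oriented saddle move changes $t$ by at most $\frac12$.
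\end{prop}

\begin{proof}
For a planar grid diagram $\G$, let $\G^\circ$ be obtained by adding a new bottom row and a new left column, with a free $O_0$ in their common square. We first show that $t(\G^\circ)$ is a link invariant. Two planar diagrams of a link are related by commutations and (de)stabilizations \cite[Theorem 3.1.9]{OSS}. Define an \textit{elementary move} to be the insertion of a free marking, followed by a swap involving it as in Lemma \ref{swap}(b). By (\ref{eqfree}), elementary moves preserve $t$. Every stabilization is an elementary move along a block with two rows.

A commutation is an elementary move followed by the inverse of one, as in \cite{DP}. Suppose a row containing $O$ and $X$ is to be moved past an adjacent row $H$. Insert a free $O'$ in a new row on the far side of $H$ and a new column next to $V_O$. The markings of $H$ do not separate $O$ from $X$, so some block of three rows with corners $X$ and $O'$ has no markings in its interior. Swap along it. The two $X$'s in the row and column of $O$ now lie in adjacent columns. Swapping them makes $O$ free, and deleting $O$ gives the commuted diagram. Columns are treated in the same way.

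Next we show that $t(\G^\circ) = t(\G) + \frac12$ when $\G$ has an $O$ in the square $(0,0)$. By Lemma \ref{sum} with $n_1 = 1$, the poset $\T(\G)$ with its realization is a lower set of $\T(\G^\circ)$, and the level increases by $\frac12$. Consider the fibers in the proof of Lemma \ref{delete}, for the deletion of the free marking of $\G^\circ$. Their description as posets does not depend on which marking is called $O_0$. The set $\T(\G)$ consists of one minimal element from each zigzag. So $\T_k(\G) \subset \T_{k+1/2}(\G^\circ)$ is an isomorphism on homology, and hence an equivalence, for all $k$.

A split unknot can be added by inserting two diagonally adjacent free markings and swapping their $X$'s. This changes $t$ by $1 - \frac12$. Finally, every oriented saddle is realized on a suitable diagram by a swap along a block without interior squares (\cite{SarTau}, \cite[Section 8.3]{OSS}), so Lemma \ref{swap}(a) applies.
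\end{proof}

\section{The Concordance Homomorphisms}\label{secconc}

For a knot $K$ we define $\tau_E(K) = t(K)$.

\begin{lemma}\label{subadd}
$t(K_1 \# K_2) \leq t(K_1) + t(K_2)$.
\end{lemma}

\begin{proof}
Take diagrams $\G_1, \G_2$, and place the $O$'s of $\G$ as in Lemma \ref{sum}. Put the $X$'s of $\G_1$ in columns $0, \dots, n_1 - 1$ and rows $1, \dots, n_1$, its row $0$ becoming row $n_1$. Similarly, put those of $\G_2$ in columns $n_1, \dots, n-1$ and rows $n_1 + 1, \dots, n$. Drawn with row $n$ at the top, $\G$ is a diagram of $K_1 \# K_2$.

We have $a(z^+) = -\frac12 M_X(x^+)$. In the fundamental domain $(0,n] \times [1,n+1)$ the Maslov function is $M_X(x) = \mathcal{J}(x - \mathbb{X}, x - \mathbb{X})$, with no constant term. There $x^+ - \mathbb{X}$ is the sum of the corresponding terms for $\G_1$ and $\G_2$. Each has total mass zero, and the second lies entirely northeast of the first. So $a(z^+)$ is additive. By Lemma \ref{sum}, $\T_{k_1}(\G_1) \times \T_{k_2}(\G_2)$ is then a lower set of $\T_{k_1+k_2}(\G)$. If both factors are onto, external products in $E$-homology show that it is onto.
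\end{proof}

Choose an integer $c_X$ for each $X$. For a set $I$ of $X$'s, put $Q_I = \{z \in \T : h_z(X) \leq c_X \text{ for } X \in I\}$.

\begin{lemma}\label{release}
Suppose that the row and column of some $O$ each contain exactly one $X$, and that one of these, $X_1$, is in $I$ while the other is not. Then $Q_I \subset Q_{I \setminus \{X_1\}}$ is an equivalence.
\end{lemma}

\begin{proof}
Say that $X_1$ lies in $V_O$. The complement of $Q_I$ does not depend on the heights in $H_O$, and $h(X_1)$ is bounded below on it. Apply Lemma \ref{acyclic}(a).
\end{proof}

Now let $\G$ be a diagram of a knot $K$ without free markings. Put
\[Q(c) = \{h(X) \leq c_X \text{ for all } X\}, \qquad Q^+(c) = \{h(X) > c_X \text{ for all } X\}, \qquad k(c) = a(z^+) + \sum c_X.\]
Since $K$ is connected, the deck group acts simply transitively on the vectors $(h(X))_X$ with a given sum. So both sets are finite. Also $Q(c) \subset \T_{k(c)}$.

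\begin{lemma}\label{dual}
If $Q(c)$ is not onto, then $t(-K) \leq -k(c) - 1$.
\end{lemma}

\begin{proof}
Consider the cube $I \mapsto \X(Q_I)$. Its initial vertex is $\X(Q(c))$ and its total cofiber is $\X(Q^+(c))$. Applying Lemma \ref{release} along the knot, we see that every other vertex maps to $\X(\T)$ by an equivalence. So $\X(Q^+(c))$ is the $(n-1)$-fold suspension of the cofiber of $\X(Q(c)) \to \Sph$. Hence
\begin{equation}\label{eqdim}
\dim E_*\X(Q^+(c)) - \dim E_*\X(Q(c)) = \begin{cases} -1 & \text{if } Q(c) \text{ is onto,} \\ +1 & \text{otherwise.} \end{cases}
\end{equation}
Rotating $\G$ by a quarter turn about $O_0$ gives a diagram $\G^*$ of $-K$. The rotation reverses all domains, so it identifies $\PP_n$ with $\PP_n^{\mathrm{op}}$ and, after a translation, $\T(\G^*)$ with $\T(\G)^{\mathrm{op}}$. Heights change sign, up to constants. Both Maslov functions change by $M \mapsto 1 - n - M$, so $a^* = n - 1 - a$. Thus $Q^+(c)$ and $Q(c)$ become $Q(c^*)$ and $Q^+(c^*)$, where $k(c^*) = -k(c) - 1$. Their spectra are replaced by the duals, whose $E$-homology has the same dimension. By (\ref{eqdim}), exactly one of $Q(c)$ and $Q(c^*)$ is onto.
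\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Taking $k(c) = t(K) - 1$ in Lemma \ref{dual} gives $t(K) + t(-K) \leq 0$. With Lemma \ref{subadd}, this gives $t(U) = 0$.

Say that $K'$ is a \textit{fusion} of $K$ if it is obtained from the union of $K$ and $b$ split unknots by $b$ saddles. Then $t(K') \geq t(K)$ by Proposition \ref{invariance}. The ribbon knot $K \# -K$ is a fusion of the unknot, so
\[0 \leq t(K \# -K) \leq t(K) + t(-K) \leq 0.\]
Hence $t(-K) = -t(K)$. Applying Lemma \ref{subadd} to $-K_1$ and $-K_2$ now shows that $t$ is additive. Similarly, fusions preserve $t$. If two knots are joined by a cobordism of genus $g$, then suitable fusions of them differ by $2g$ saddles \cite[Proposition 2.6.11]{OSS}. So their values of $t$ differ by at most $g$. This proves concordance invariance and the genus bound. Lemma \ref{dual} now also gives
\begin{equation}\label{eqQ}
Q(c) \text{ is onto} \iff k(c) \geq \tau_E(K).
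\end{equation}

Send $z \in Q(c)$ to the monomial $x \prod_X U_X^{c_X - h_z(X)}$. This identifies the $\F$-chain complex of $Q(c)$ with the part in Alexander grading $-k(c)$ of the unblocked grid complex $\mathit{GC}^-$, for the diagram with $X$'s and $O$'s exchanged. That diagram represents the reverse of $K$. The inclusion into $\T$ inverts the variables $U_X$, which all act alike on homology. So for $E = H\F$, the set $Q(c)$ is onto exactly when there is a non-torsion class in grading $-k(c)$. By the description of $\tau$ in \cite[Section 6.1]{OSS}, this means $k(c) \geq \tau(K)$. Thus $\tau_{H\F} = \tau$.

Finally, let $n = p + q$, and place $O$'s in the squares $(i,i)$ and $X$'s in the squares $(i,i+p)$. This is a diagram of $T_{p,q}$ or its mirror. We have
\[M_X(x^+) = \binom{n}{2} - (n^2 - 2pq) + \left(\binom{n}{2} - pq\right) + 1 = (p-1)(q-1).\]
So $t \leq a(z^+) = -(p-1)(q-1)/2$, and the genus bound forces equality. The case $E = H\F$ shows that the knot is $-T_{p,q}$.
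\end{proof}

Since knot Floer homology detects the genus \cite{OSgenus}, the identification with $\mathit{GC}^-$ also shows that
\begin{equation}\label{eqgenus}
\min\{k(c) : H_*(Q(c); \F) \neq 0\} = -g(K).
\end{equation}

\section{Heegaard Diagrams with Forced Points}\label{secforced}

The knots we need are given by Heegaard diagrams, and their grids are too large to handle. So we add extra basepoints, which give extra filtrations. With enough filtrations, homology will determine the homotopy type through Lemma \ref{lift}. In this section homology has $\F$ coefficients.

Let $\HH = (\Sigma, \boldsymbol{\alpha}, \boldsymbol{\beta}, w)$ be a pointed Heegaard diagram of $S^3$. Any two generators are joined by a unique domain with multiplicity zero at $w$. Let $\Gen(\HH)$ be the set of generators, with $x \geq y$ when the domain from $x$ to $y$ is positive. Further basepoints $p_0, \dots, p_m$ give each generator a \textit{multidegree} in $\Z^{m+1}$, up to an overall shift, and these filter $\CF(\HH)$. The points $w$ and $p_0$ determine a knot $K$.

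\begin{prop}\label{many}
There are an admissible set $\Omega$ in some $\PP_n$ and an order-preserving map $\ell = (\ell_0, \dots, \ell_m) \colon \Omega \to \Z^{m+1}$, bounded below and with finite fibers, such that:
\begin{enumerate}
\item[(a)] the chain complex of $\Omega$, filtered by $\ell$, is filtered homotopy equivalent to $\CF(\HH)$;
\item[(b)] the maps $\X(\{\ell_0 \leq j\}) \to \X(\Omega)$ are equivalent to maps $\X(Q(c)) \to \Sph$ for a diagram of $K$, with $k(c) - j$ independent of $j$.
\end{enumerate}
\end{prop}

\begin{proof}
The flow lines through the $p_i$ form a bouquet of $m + 1$ oriented loops, whose vertex is a ball around the flow line through $w$. This is a transverse spatial graph, so it has a grid diagram \cite{HO}. In it the vertex is $O_0$, the row and column of $O_0$ contain $m+1$ $X$'s each, and all other rows and columns contain one. We may assume that each loop passes through at least two $X$'s. Choose one, $X_i$, on the $i$-th loop. Let $\Omega \subset \T$ be the set where $h(X) \leq 0$ for all other $X$'s, and put $\ell_i = h(X_i)$.

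The deck group acts simply transitively on the vectors $(h(X))_X$ with a given sum along each loop. So $\ell$ is bounded below and has finite fibers. As in the proof of Theorem \ref{thmA}, its sublevel sets span the multigraded pieces of the complex over $\F[U_X]$ that counts rectangles avoiding the $O$'s.

This complex is the Floer complex of the sutured exterior of the bouquet, with one suture and one variable for each marking, and with the variables of the $O$'s set to zero. Its multigraded homotopy type depends only on the sutured manifold \cite[Theorem 1.1]{AE}. Adding a pair of sutures along a loop adjoins a variable $U'$ and passes to the mapping cone of $U - U'$, where $U$ is a variable on the same loop (\cite[Section 7]{AE}; compare \cite[Section 2]{MOS}). This does not change the homotopy type over the old variables. Removing all such pairs leaves the sutured manifold described by $\HH$ and the $p_i$, which proves (a).

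For (b), apply Lemma \ref{release} along each loop, moving outward from $X_i$. It shows that $\Omega \subset \T$ is an equivalence, and that in $\{\ell_0 \leq j\}$ we may drop the conditions on the loops $1, \dots, m$. Then delete the $O$'s on those loops by Lemma \ref{delete}.
\end{proof}

At a crossing of $\HH$, call two opposite quadrants \textit{outgoing} if they play the role of NE and SW in the definition of a domain, and call the other two \textit{incoming}. The next definition is modelled on the contact generator of \cite{HKM}.

\begin{definition}
A forcing surface is a regular neighborhood $F \subset \Sigma$ of a wedge of $b$ circles based at $w$, where the $i$-th circle passes through a crossing $c_i \in \alpha_i \cap \beta_i$ by way of its outgoing quadrants, and otherwise misses the curves. The $2b$ curves $\alpha_i, \beta_i$ are required to be distinct. We write $\Gen_F$ for the set of generators containing every $c_i$.
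\end{definition}

The outgoing quadrants at $c_i$ lie in the region of $w$. So a positive domain starting in $\Gen_F$ vanishes on $F$, has no boundary on $\alpha_i$ or $\beta_i$, and ends in $\Gen_F$. In particular $\Gen_F$ is a lower set.

\begin{prop}\label{forced}
Let $F$ be a forcing surface with connected boundary. There is a $2$-local $\Gen(\HH)$-spectrum $\Y$, whose values on convex sets are $2$-locally finite and have the homology of the corresponding subquotients of $\CF(\HH)$, with the following property. If $\Y(\Gen_F) \not\simeq 0$, then there is a knot $K$ for which the map $\X(Q(c)) \to \Sph$ with $k(c) = -g(K)$ is $2$-locally equivalent to $\Y(\Gen_F) \to \Y(\Gen(\HH))$.
\end{prop}

\begin{proof}
The curve $\partial F$ passes through each of the $2b$ incoming quadrants. Orient it so that it enters each one across an $\alpha$-curve and leaves across a $\beta$-curve. Move $w$ onto $\partial F$, and label the crossings $A_1, B_1, \dots, A_{2b}, B_{2b}$ in order from $w$. As in \cite{BVV}, push each $B_l$ forward along $\partial F$ past all later $A_k$, by nested finger moves. Call the result $\HH'$. Put $p_0$ on $\partial F$, between the $A$'s and the $B$'s, and let $K$ be the resulting knot. Let $F^+$ be a small neighborhood of $F$ containing the fingers. Put one of the points $p_1, \dots, p_m$ in each component of the complement of $F^+$ and the curves. Apply Proposition \ref{many} to $\HH'$, and write $\ell' = (\ell_1, \dots, \ell_m)$.

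The arc of $\partial F$ from $w$ to $p_0$ meets no $\beta$-curve and contains every point of $\partial F \cap \boldsymbol{\alpha}$. So, with a suitable shift,
\begin{equation}\label{eqcount}
\ell_0(x) = -\#(x \cap F) \geq -b.
\end{equation}
Let $C$ be the associated graded complex of $\CF(\HH')$ for $\ell'$, and let $C_0 \subset C$ be the subcomplex where $\ell_0 = -b$. We compute the homology of both.

The finger moves miss $p_1, \dots, p_m$, and every region of $\HH$ contains $w$ or one of these points. Hence distinct generators of $\HH$ have distinct values of $\ell'$, and the order of $\Gen(\HH)$ is induced from $\Z^m$. Moreover $H_*(C)$ is one-dimensional at each of these values, and zero elsewhere.

Consider a path from $w$ through the core of $F$ which then leaves $F^+$ between $B_k$ and $A_{k+1}$. It crosses only the two sides of each of the first $k$ fingers. So the coordinate of $\ell'$ at its end is, up to sign and shift, the number of points of a generator on those fingers beyond the path. Every new crossing is counted for some $k$. Therefore no generator using a new crossing has the same $\ell'$ as a generator of $\HH$. It follows that the elements of $\Gen_F$ give independent classes in $H_*(C_0)$, and that these map to the corresponding classes in $H_*(C)$.

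We claim that $H_*(C_0)$ contains nothing else. The $\alpha$-curves of $\HH'$ meet $F$ in a basis of arcs, with ends on the part of $\partial F$ from $w$ to $p_0$. The $\beta$-curves meet $F$ in a basis of arcs with ends on the remaining part. Any two bases with ends on a fixed boundary interval are related by arc slides within that interval \cite[Theorem 5.3]{Bene}. So we may slide the $\beta$-arcs to the basis dual to the $\alpha$-arcs, in which the $i$-th $\alpha$-arc meets the $j$-th $\beta$-arc in $\delta_{ij}$ points.

Each arc slide comes from a handleslide of the $\beta$-curves that misses all basepoints. The $\alpha$-curves are unchanged, so the argument for (\ref{eqcount}) applies to triangles too. The handleslide and isotopy equivalences therefore preserve the subcomplex of generators with $b$ points in $F$. In the final diagram, such a generator consists of the $b$ dual crossings and a matching of the curves disjoint from $F$. There are $|\Gen_F|$ of these. So $\dim H_*(C_0) \leq |\Gen_F|$, which proves the claim.

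The fibers of $\ell$ are finite, and all but finitely many have zero homology. So all our spectra are $2$-locally finite, and homology detects $2$-local equivalences. Let $\Y$ be the $\Gen(\HH)$-spectrum obtained from $\ell' \colon \Omega \to \Z^m$ by Lemma \ref{push}. Let $\Lambda \subset \Z^m$ be the lower set generated by $\ell'(\Gen_F)$. The computations above show that both maps
\[\X(\{\ell_0 \leq -b\}) \longleftarrow \X(\{\ell_0 \leq -b,\ \ell' \in \Lambda\}) \longrightarrow \X(\{\ell' \in \Lambda\})\]
are $2$-local equivalences. The last term localizes to $\Y(\Gen_F)$. Lower levels of $\ell_0$ have zero homology by (\ref{eqcount}). So if $\Y(\Gen_F) \not\simeq 0$, this level corresponds to $k(c) = -g(K)$ by (\ref{eqgenus}).
\end{proof}

\section{Knots from Independence Complexes}\label{secind}

For a finite graph $\Gamma$, let $\Ind(\Gamma)$ be the poset of independent sets of vertices, including the empty set. It is rigid: filtering $\End$ by the larger set of each pair leaves only $(\emptyset \geq \emptyset)$. Its realization $Z(\Gamma)$ has the following model. Take the smash product of copies of $[0,1]$, based at $0$, one for each vertex. Inside it, take the points whose coordinates less than $1$ form an independent set. This is the suspension of the independence complex of $\Gamma$. A maximal independent set $W$ gives a \textit{collapse map} $Z(\Gamma) \to \Sph^{|W|}$ onto its cell. Independence complexes play a similar role in extreme Khovanov homology \cite{GMS}.

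\begin{lemma}\label{graph}
For each map $\varphi \colon Y \to \Sph$ of finite spectra, there is a graph $\Gamma$ with a maximal independent set $W$ whose collapse map is equivalent to $\Sigma^{|W|}\varphi$. We may arrange that each component of $\Gamma - W$ is a star, and that no vertex of $W$ has two neighbors in one component.
\end{lemma}

\begin{proof}
The spectrum $Y$ is obtained from the fiber of $\varphi$ by attaching one cell, and $\varphi$ is the collapse onto that cell. After suspending, we may take the attaching map to be a simplicial map of finite complexes. Triangulate its cone and subdivide barycentrically, so that the result is a flag complex with a top simplex $W_0$ in the interior of the new cell. Its graph of non-edges $\Gamma_0$, with the set $W_0$, has the required collapse map.

Now take an edge $uu'$ with $u, u' \notin W_0$, and replace it by a path $u, v, b, v', u'$, as in \cite{Cs}. Call the result $\Gamma_1$. Let $A \subset Z(\Gamma_1)$ be spanned by the sets that do not contain both $u$ and $u'$. The remaining sets are matched by adding $b$, so $A \simeq Z(\Gamma_1)$. In $A$, the sets without $b$ span an acyclic subcomplex: once the old vertices are fixed, at least one of $v, v'$ may be added or removed freely. The quotient of $A$ by this subcomplex is $\Sigma Z(\Gamma_0)$. These equivalences carry the collapse onto $W_0 \cup \{b\}$ to the suspension of the collapse onto $W_0$. Do this for every edge of $\Gamma_0 - W_0$.
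\end{proof}

Form $\Gamma^+$ by joining each $v \in W$ to a new \textit{pendant} vertex $d_v$. The collapse map $Z(\Gamma^+) \to \Sph^{|W|}$ is an equivalence. Indeed, every independent set other than $W$ misses a first element $v$ of $W$, and is matched by adding or removing $d_v$. Hence
\begin{equation}\label{eqphi}
\text{the inclusion } Z(\Gamma) \to Z(\Gamma^+) \text{ is equivalent to } \Sigma^{|W|}\varphi.
\end{equation}

We now build a sutured Heegaard diagram from $\Gamma^+$. Give each pendant vertex a \textit{leg}, that is, an edge with only one end. Order the stars of $\Gamma - W$. At each $v \in W$, order the edges cyclically, beginning with the pendant edge and continuing in the order of the stars. At the center of each star, list the edges of the star consecutively. At the other vertices use any cyclic order.

For each vertex $v$, with edges $e_1, \dots, e_k$, take a $2k$-gon $\Pi_v$ with consecutive corners
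\[p(v,e_1),\ q(v,e_1),\ p(v,e_2),\ \dots,\ q(v,e_k).\]
Label the side from $p(v,e_i)$ to $q(v,e_i)$ by $\alpha_{e_i}$, and the next side by $\beta_{e_{i+1}}$. Orient $\Pi_v$ as a domain from its $q$-corners to its $p$-corners. For each edge $e = vv'$, identify $p(v,e)$ and $p(v',e)$ to a single crossing $p_e$, with $\Pi_v$ and $\Pi_{v'}$ in opposite quadrants. For a leg $e$ at $v$, put $p_e = p(v,e)$. Each $\alpha_e$ and $\beta_e$ is now an arc. Thicken the union of the polygons to a surface, extend the arcs to its boundary, and close up each arc through a new band.

For each leg $f$, the outgoing quadrants at $p_f$ meet the boundary. Let $\gamma_f$ be a properly embedded arc through them which meets the curves only at $p_f$. Attach more bands to the boundary until the surface cut along all the $\gamma_f$ has connected boundary. Call the resulting diagram $\HH_0 = (\Sigma_0, \boldsymbol{\alpha}, \boldsymbol{\beta})$.

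The regions of $\HH_0$ that miss the boundary are exactly the $\Pi_v$. For $I \in \Ind(\Gamma^+)$, let $x_I$ be the generator consisting of all $q(v,e)$ with $v \in I$, and all $p_e$ with $e$ not incident to $I$. Suppose $\sum m_v \Pi_v$ is a domain from some generator to $x_\emptyset$. The $q$-corners force $m_v \in \{0,1\}$, and the $p$-corners force $m_v + m_{v'} \leq 1$ on each edge. So no domain joins an $x_I$ to a generator of any other form, and the $x_I$ are ordered by inclusion.

\begin{lemma}\label{product}
Handleslides, isotopies and destabilizations turn $\HH_0$ into a surface with no curves.
\end{lemma}

\begin{proof}
Suppose that a curve meets the curves of the other family in a single point. Handleslides then make the two curves through that point disjoint from all others, without changing the remaining crossings, and we can destabilize. We say that the two curves \textit{cancel}.

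Let $d_v$ have edge $e$ and leg $f$. Slide $\alpha_e$ over $\alpha_f$ across the rectangle $\Pi_{d_v}$. This removes $p_e$ and $q(d_v,e)$, and creates no crossings. Now $\beta_f$ cancels $\alpha_f$, and $\alpha_e$ cancels the $\beta$-curve of the next edge at $v$. Do this for every $v \in W$.

Next take the stars in order. When we reach a star, $\beta_e$ has been cancelled for every edge $e$ joining it to $W$. Every vertex of the star has such an edge, since $W$ is maximal. So the $\alpha$-curve of the last edge of the star meets only the $\beta$-curve of that edge, and they cancel. The same then holds for the earlier edges of the star in turn. After this, for each edge $e$ from the star to a vertex $v \in W$, the curve $\alpha_e$ meets only the $\beta$-curve of the next edge at $v$. Cancel these as well. In the end no curves remain.
\end{proof}

\begin{lemma}\label{close}
The diagram $\HH_0$ is contained in a pointed diagram $\HH$ of $S^3$ with forcing surfaces $F_0 \subset F$, such that:
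\begin{enumerate}
\item[(a)] $\Gen_{F_0}$ is the poset of generators of $\HH_0$, and its span includes into $\CF(\HH)$ by a quasi-isomorphism;
\item[(b)] $\partial F$ is connected, and $\Gen_F$ consists of the generators of $\HH_0$ that contain $p_f$ for every leg $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F_0$ be a copy of the surface produced by Lemma \ref{product}. Present it as a disk with $r$ bands, with cocores $a_1, \dots, a_r$. We form the open book diagram of \cite{HKM} on the double of $F_0$. Let $b_i$ be a pushoff of $a_i$ that crosses it at one point $c_i$, chosen so that the thin triangles between them are the incoming quadrants. Let $\psi = \psi_1 \circ \dots \circ \psi_r$, where $\psi_i$ is a Dehn twist along a curve that runs once over the $i$-th band and over no other. Choose its sign so that $\psi_i(b_i)$ can be isotoped off $a_i$. Then $\psi(b_j)$ misses $a_i$ for $i \geq j$.

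The curves of the diagram are $a_i \cup a_i$ and $b_i \cup \psi(b_i)$, where the second arc of each lies in the second half of the double. Put $w$ in the large region of $F_0$. The curves cancel in pairs, so this is a diagram of $S^3$. It has the single generator $\{c_1, \dots, c_r\}$, and $F_0$ is a forcing surface.

Now reverse the moves of Lemma \ref{product} in the second half. Whenever one of the $2r$ curves above is in the way, isotope it or slide it over the curves of $\HH_0$. Finally, remove the intersections of these $2r$ curves with each $\gamma_f$, by sliding them along $\gamma_f$ over $\alpha_f$ or $\beta_f$. The result is a diagram $\HH$ on $F_0 \cup \Sigma_0$. Let $F$ be the union of $F_0$ with neighborhoods of the $\gamma_f$. Then (b) holds by our choice of $\Sigma_0$.

For (a), put basepoints in the incoming quadrants at the $c_i$. The sum of their multiplicities filters the complex by the number of $c_i$ that a generator omits, and the lowest level is $\Gen_{F_0}$. All our moves miss these basepoints, so they preserve the filtered homotopy type. In the initial diagram the lowest level is the whole complex.
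\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $\Gamma$ from Lemma \ref{graph} and $\HH$ from Lemma \ref{close}, and let $\Y$ be given by Proposition \ref{forced}. By Lemma \ref{close}(a), $\Y(\Gen_{F_0}) \simeq \Y(\Gen(\HH)) \simeq \Sph_{(2)}$. The poset $\Gen_{F_0}$ is the disjoint union of $\Ind(\Gamma^+)$ and a remainder $\mathscr{R}$, with no relations between them. So $\Y$ splits over it as a wedge.

A covering relation in $\Ind(\Gamma^+)$ is given by an embedded polygon $\Pi_v$ with no point of the generator in its interior. Such a polygon contributes $1$ to the differential \cite[Section 9]{Ras}. So the restriction of $\Y$ to $\Ind(\Gamma^+)$ is a $2$-local realization, up to suspension. By Lemma \ref{lift}, it is equivalent to a suspension of $Z(\Gamma^+)_{(2)}$ as an $\Ind(\Gamma^+)$-spectrum. In particular $\Y(\Ind(\Gamma^+))$ is a sphere. It must therefore be all of $\Sph_{(2)}$, and $\Y(\mathscr{R}) \simeq 0$.

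The generator $x_I$ contains every $p_f$ exactly when $I$ has no pendant vertex. So $\Gen_F$ is the disjoint union of $\Ind(\Gamma)$ and a subset of $\mathscr{R}$. By (\ref{eqphi}), the map $\Y(\Gen_F) \to \Y(\Gen(\HH))$ is the localization of
\begin{equation}\label{eqfinal}
\varphi \vee 0 \colon Y \vee Y' \longrightarrow \Sph
\end{equation}
for some spectrum $Y'$. Its source is nontrivial. So Proposition \ref{forced} gives a knot $K'$ for which (\ref{eqfinal}) is $2$-locally the map $\X(Q(c)) \to \Sph$ at $k(c) = -g(K')$. We always have $\tau_E(K') \geq -g(K')$. By (\ref{eqQ}), equality holds if and only if $E_*\varphi \neq 0$. Take $K = -K'$.
\end{proof}

\begin{remark}
The spectrum $\X(Q(c))$ in this proof has the homology of the extremal knot Floer group of $K'$. Taking $Y = \Sigma^\infty \mathbb{CP}^2$ makes $Sq^2$ nonzero on it. So in our model, the vanishing that \cite{Tao} found for small knots does not persist.
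\end{remark}

\section{Morava $K$-Theories}\label{secmorava}

We use the following results.

\begin{itemize}
\item For each $1 \leq n < \infty$ there is a finite $2$-torsion spectrum $Y_n$ such that $K(m)_*Y_n \neq 0$ exactly for $n \leq m \leq \infty$. It has a self-map $\Sigma^d Y_n \to Y_n$ which is an isomorphism on $K(n)_*$ and zero on $K(m)_*$ for every $m \neq n$ \cite{HS}.

\item Every slice-torus invariant equals the genus on strongly quasipositive knots (\cite{Liv}; see also \cite{Lew}). By Theorem \ref{thmA} this applies to each $\tau_E$.

\item Every knot is topologically concordant to a strongly quasipositive knot \cite[Theorem 1]{BF}.
\end{itemize}

Write $DY$ for the Spanier-Whitehead dual of a finite spectrum $Y$. A map $Y' \to Y$ is nonzero on $E_*$ exactly when its adjoint $Y' \wedge DY \to \Sph$ is, because all $E$-modules are free. Let $J_0$ be the positive Whitehead double of the right-handed trefoil. It has genus one, and is strongly quasipositive and topologically slice.

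\begin{proof}[Proof of Theorem \ref{thmC}]
For $0 \leq m < \infty$ put $\delta_m = \tau - \tau_{K(m)}$. Apply Theorem \ref{thmB} to the evaluation map $Y_n \wedge DY_n \to \Sph$. We obtain a knot $K_n$ such that $\tau_{K(m)}(K_n) = g(K_n)$ exactly for $n \leq m \leq \infty$. So $\delta_m(K_n) = 0$ for $m \geq n$, while $\delta_{n-1}(K_n) > 0$.

Add to $K_n$ a strongly quasipositive knot which is topologically concordant to $-K_n$. This makes it topologically slice and changes no $\delta_m$. The matrix $(\delta_m(K_{n+1}))_{m,n \geq 0}$ is triangular with nonzero diagonal, so the $\delta_m$ are independent on topologically slice knots. They all vanish on $J_0$, while $\tau(J_0) = 1$. Hence $\tau$ and the $\delta_m$ together are independent.
\end{proof}

\begin{lemma}\label{nu}
If $K$ has genus $g \geq 1$ and $\tau(K) < g$, then $\nu^+(K) < g$.
\end{lemma}

\begin{proof}
Let $C$ be a reduced model of $\mathit{CFK}^\infty(K)$, so that $|j - i| \leq g$ on generators. The subcomplex $C\{i \leq 0,\ j \leq g-1\}$ of $C\{i \leq 0\}$ has quotient $C\{i = 0,\ j = g\}$. The quotient map factors through $C\{i = 0\} = \CF(S^3)$, and it kills the generator of homology because $\tau(K) < g$. So the generator of $\mathit{HF}^-(S^3)$ comes from the subcomplex. This says that $V_{g-1}(K) = 0$, that is, $\nu^+(K) \leq g - 1$.
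\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Apply Theorem \ref{thmB} to the adjoint $\Sigma^d Y_n \wedge DY_n \to \Sph$ of the self-map. We obtain a knot $K_0$ such that $\tau_{K(m)}(K_0) = g(K_0)$ exactly for $m = n$. Let $J$ be strongly quasipositive and topologically concordant to $-K_0$. Put $K_1 = K_0 \# J \# J_0$ and $g = g(K_1)$.

The knot $K_1$ is topologically slice, and $\tau_{K(n)}(K_1) = g$. For $m \neq n$ we have $-g < \tau_{K(m)}(K_1) < g$, where the first inequality uses the summand $J_0$. This includes $m = \infty$, so $\nu^+(\pm K_1) \leq g - 1$ by Lemma \ref{nu}.

Let $K$ be the connected sum of $N$ copies of $K_1$. By Theorem \ref{thmA}, $\tau_{K(n)}(K) = g_4(K) = g(K) = Ng$, and $|\tau_{K(m)}(K)| \leq Ng - N$ for $m \neq n$. Since $\nu^+$ is subadditive \cite{BCG}, also $\nu^+(\pm K) \leq Ng - N$.
\end{proof}

\end{document}
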